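\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
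\newcommand{\N}{\operatorname{N}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\gr}{\operatorname{gr}}

\title[Exponential growth of heights]{Exponential growth of heights for automorphisms in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in positive characteristic, heights grow exponentially along every Zariski dense orbit of a positive entropy automorphism of a projective variety.
There is no restriction on the dimension, the singularities, the canonical class or the reduction of the variety.
It follows that the Kawaguchi-Silverman conjecture holds in positive characteristic for every automorphism whose expanding cohomological Lyapunov multipliers are all equal, and in particular whenever $\lambda_2\le\lambda_1$.
\end{abstract}

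\maketitle

\tableofcontents

\section{Introduction}

Throughout, $\kk$ is an algebraically closed field of characteristic $p>0$, and $\FF\subseteq\kk$ is the algebraic closure of $\FF_p$.

\subsection{Arithmetic degrees of automorphisms}
Let $f$ be a surjective endomorphism of a projective variety $X$.
The Kawaguchi-Silverman conjecture predicts that the growth rate $\alpha_f(x)$ of the height along a Zariski dense orbit is the first dynamical degree $\delta_f$.
Much of the progress in characteristic zero comes from equivariant fibrations.
For instance, Meng, Wang and Yang \cite{MWY25} obtain a polarized factor from the dynamical Iitaka fibration of the ramification divisor, and settle the conjecture on smooth Mori fibre spaces over abelian varieties.

An automorphism has no ramification divisor and no polarized factor.
For automorphisms in characteristic zero, the known cases include surfaces \cite{Kaw08}, abelian varieties \cite{KS16a, Sil17} and hyperk\"ahler varieties \cite{LS21}.
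On an arbitrary variety, the available information is expressed through Xie's \emph{cohomological Lyapunov multipliers}
$$\delta_f=\mu_1(f)\ge\cdots\ge\mu_{\dim X}(f),\qquad \mu_i(f)\coloneqq\lambda_i(f)/\lambda_{i-1}(f),$$
where the $\lambda_i(f)$ are the dynamical degrees.
Following work of Matsuzawa and Wang \cite{MW22} and of Matsuzawa on generic orbits, Song, Xie and Yang \cite{SXY25} proved in characteristic zero that the arithmetic degree of a dense orbit is one of the $\mu_i(f)$.
This gives the conjecture when $\lambda_2(f)<\lambda_1(f)$.

When $1$ is a multiplier, such arguments give no nontrivial lower bound for $\alpha_f(x)$.
This happens already for threefold automorphisms with $\lambda_1=\lambda_2$.
They therefore leave open the qualitative form of the conjecture, which is also the principle behind Halburd's Diophantine test for integrability \cite{Hal05}.

\begin{question}\label{que: main}
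Suppose $\delta_f>1$. Does the height grow exponentially along every Zariski dense orbit?
\end{question}

\subsection{Main theorem}
We answer Question \ref{que: main} for all automorphisms in positive characteristic.
Heights are taken over a finitely generated field of definition, as in \cite{XY25, Zho26}; see Section \ref{subsec: heights}.
Over a global function field they are the usual Weil heights.

\begin{theorem}\label{mainthm}
Let $f$ be an automorphism of a projective variety $X$ over $\kk$ with $\delta_f>1$.
If the forward orbit of $x\in X(\kk)$ is Zariski dense, then $\alpha_f(x)>1$.
\end{theorem}

Thus the height sequence of a single point decides whether its orbit closure has positive entropy.

\begin{corollary}\label{maincor: entropy}
Let $f$ be an automorphism of a projective variety $X$ over $\kk$, and let $x\in X(\kk)$.
Choose $m>0$ such that the closure $Y$ of the forward $f^m$-orbit of $x$ is irreducible.
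Then the following are equivalent.
\begin{enumerate}
\item $\alpha_f(x)=1$.
\item The height of $f^n(x)$ is bounded by a polynomial in $n$.
\item $\delta_{f^m|_Y}=1$.
\end{enumerate}
\end{corollary}

\subsection{Kawaguchi-Silverman conjecture}
The conjecture was stated over $\overline{\mathbb{Q}}$ in \cite{KS16b}.
Zhou \cite{Zho26} formulates it over $\kk$, and verifies it for endomorphisms at points which are generic over the field of definition.
For automorphisms it reads as follows.

\begin{conjecture}[KSC]
Let $f$ be an automorphism of a projective variety $X$ over $\kk$.
Then $\alpha_f(x)=\delta_f$ for every $x\in X(\kk)$ with Zariski dense forward orbit.
\end{conjecture}

\begin{corollary}\label{maincor: ksc}
In the situation of Theorem \ref{mainthm}, the number $\alpha_f(x)$ is one of the multipliers $\mu_i(f)$ greater than $1$.
KSC holds for every automorphism over $\kk$ whose multipliers greater than $1$ are all equal.
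In particular, it holds in any dimension if $\lambda_2(f)\le\lambda_1(f)$.
\end{corollary}

\begin{corollary}\label{maincor: threefold}
Let $f$ be an automorphism of a projective threefold over $\kk$.
Then KSC holds for $f$, except possibly when $\lambda_1(f)<\lambda_2(f)<\lambda_1(f)^2$.
It always holds for at least one of $f$ and $f^{-1}$.
\end{corollary}

\subsection{New ingredients and comments}
The proof constructs no fibration.
Suppose $\alpha_f(x)=1$, and let $Z$ be a largest subvariety through $x$ on which the iterates of $f$ have polynomial degree growth.
After spreading out over $\FF$, the subvarieties $Z$ and $f^j(Z)$ have contact of order $j$ at a fixed closed point whenever $j$ is a power of $p$.
Positive entropy supplies functions that vanish to very high order along $Z$, although they involve only the first $n\ll j$ iterates of $f$.
Two interpolation determinants, one along $Z$ and one along $f^j(Z)$, then bound the contact by $O(n)$, which is a contradiction.

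Two points make this work.
First, at the places of bad reduction a derivative along $f^j(Z)$ costs a multiple of $j$, which may exceed the gain from the contact.
Along $Z$ it costs only a multiple of $n$.
We therefore take jets of different lengths on the two sides.
Second, when $\dim Z>0$ the relevant linear systems need not separate these jets.
We replace the usual zero estimate by a composition series built from the powers of the base ideal.

Several tools are classical.
Passing to a periodic closed point is the first step of Skolem's method, as used in \cite{BGT10}.
The congruence for $p$-power iterates is familiar from the theory of wild automorphisms \cite{Sen69}, and large contact in characteristic $p$ appears for tori in \cite{Sil04}.
Interpolation determinants and their product formula estimates go back to \cite{BP89, Lau89, Bos01, HB02}.
The principle that local positivity limits the proximity of rational points is that of \cite{MR16}.

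We do not prove the full conjecture, and we obtain nothing over $\overline{\mathbb{Q}}$.
If $1<\alpha_f(x)<\delta_f$, then $n$ would have to be comparable to $j$.
Over a number field, the contact forced at a $p$-adic place is only of order $\log j$.

\subsection{Structure of the paper}
Section \ref{sec: prelim} collects facts on heights, dynamical invariants and Taylor coefficients.
Section \ref{sec: slow} studies subvarieties with polynomial degree growth.
The auxiliary functions are constructed in Section \ref{sec: aux}.
Theorem \ref{mainthm} is proved in Section \ref{sec: proof}, and the corollaries in Section \ref{sec: cor}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Varieties and heights}\label{subsec: heights}
Varieties and subvarieties are integral.
We fix an automorphism $f$ of a projective variety $X\subseteq\PP^N$ of dimension $d$ over $\kk$, and a point $x\in X(\kk)$.
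We use the following notation.

\medskip
\begin{tabular}{p{2.2cm} p{9cm}}
$X_0,\dots,X_N$ & the homogeneous coordinates\\
$H$, $H_n$ & the hyperplane class and its pullback $(f^n)^*H$\\
$\N^1(X)$ & the real vector space of Cartier divisors modulo numerical equivalence\\
$K$ & a subfield of $\kk$, finitely generated and transcendental over $\FF$, over which $X$, $f$ and $x$ are defined
\end{tabular}
\medskip

Let $F$ be a finitely generated transcendental extension of $\FF$.
Choose a normal projective model $Y$ of $F$ and an ample $\R$-divisor $L$ on $Y$.
A \emph{place} of $F$ is a prime divisor $w$ of $Y$, and we write
$$w(a)\coloneqq(L^{\dim Y-1}\cdot w)\ord_w(a).$$
The product formula $\sum_w w(a)=0$ holds for $a\in F^*$.
Put
$$h(a_0:\cdots:a_N)\coloneqq-\sum_w\min_l w(a_l),\qquad h(a)\coloneqq h(1:a).$$
The height of a nonzero polynomial is that of its coefficient vector.
By Gauss's lemma it is additive in products.
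Hence a root of a nonzero polynomial in one variable has height at most that of the polynomial.

The height of a point is the degree of the corresponding rational map from $Y$ to $\PP^N$.
Changing $(Y,L)$, or replacing $F$ by a finitely generated extension, changes $1+h$ by at most a bounded factor (cf.~\cite[Section 2.2]{Zho26}).

\subsection{Dynamical invariants}
The dynamical degrees and the arithmetic degree are
$$\lambda_i(f)\coloneqq\lim_{n\to\infty}(H_n^i\cdot H^{d-i})^{1/n},\qquad
\alpha_f(x)\coloneqq\lim_{n\to\infty}\bigl(1+h(f^n(x))\bigr)^{1/n},$$
and $\delta_f\coloneqq\lambda_1(f)$.
The $\lambda_i(f)$ exist, are birational invariants and form a log-concave sequence \cite{Dan20}.
The existence of $\alpha_f(x)$ is recalled in Lemma \ref{lem: alpha}.
The next theorem holds in every characteristic, and is needed only for the corollaries.

\begin{theorem}[{Xie; see \cite[Theorem 2.2]{XY25}}]\label{thm: xie}
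A real number $\mu$ is one of the $\mu_i(f)$ if and only if the image of $f^*-\mu$ on $\N^1(X)$ contains no big class.
\end{theorem}

In characteristic zero, the two parts of the following lemma come from \cite{KS16a} and \cite{SXY25} respectively.
We include a proof valid over $\kk$.

\begin{lemma}\label{lem: alpha}
The following hold.
\begin{enumerate}
\item The limit $\alpha_f(x)$ exists. If it is $1$, then $h(f^n(x))$ is bounded by a polynomial in $n$.
\item If the orbit of $x$ is dense and $\alpha_f(x)>1$, then $\alpha_f(x)=\mu_i(f)$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $X$ is normal.
Then $\Pic(X)$ is an extension of a finitely generated group by the points of an abelian variety, so $f^*$ satisfies a nonzero integer polynomial on it.
Hence there is a finite dimensional $f^*$-stable subspace $V\subseteq\Pic(X)_{\R}$, spanned by line bundles, which contains $H$ and surjects onto $\N^1(X)$.
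Enlarge $K$ so that these bundles are defined over $K$.

Choose Weil heights $h_L$ depending linearly on $L\in V$, and define $\ell_n\in V^*$ by $\ell_n(L)=h_L(f^n(x))$.
Then $1+\|\ell_n\|$ is comparable to $1+h(f^n(x))$.
Moreover $\ell_{n+1}=f_*\ell_n+O(1)$, where $f_*$ is the transpose of $f^*$.
Let $\ell_n^+$ be the component of $\ell_n$ for the eigenvalues of modulus greater than $1$.
The sequence $f_*^{-n}\ell_n^+$ converges to some $\widehat\ell$, and
$$\ell_n=f_*^n\widehat\ell+O(n^{\dim V}).$$
This proves (1).
It also shows that, if $\alpha\coloneqq\alpha_f(x)>1$, every limit point of $\ell_n/\|\ell_n\|$ lies in the sum $V^*_\alpha$ of the generalized eigenspaces of modulus $\alpha$.

Assume now that the orbit is dense.
Since $K$ is countable, the orbit has a subsequence meeting each proper closed subset defined over $K$ only finitely often.
Let $\ell$ be a limit point of $\ell_n/\|\ell_n\|$ along this subsequence.
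Then $\ell\neq0$, and $\ell$ is nonnegative on big classes.
It vanishes on a numerically trivial $L$, because $H+mL$ is ample for all $m\in\Z$.

So the functionals on $\N^1(X)$ which lie in $V_\alpha^*$ and are nonnegative on big classes form a nonzero closed convex cone.
This cone contains no line and is $f_*$-stable.
By the Perron--Frobenius theorem it contains an eigenvector, whose eigenvalue must be $\alpha$.
The eigenvector vanishes on the image of $f^*-\alpha$, and it is positive on the big cone because that cone is open.
Now (2) follows from Theorem \ref{thm: xie}.
\end{proof}

\subsection{Taylor coefficients}
Let $F$ be a finitely generated extension of $K$, and let $u=(u_1,\dots,u_r)$.
A germ $\gamma\in X(F[[u]])$ is \emph{algebraic} if it factors through an \'etale neighbourhood of the origin of $\mathbb{A}^r_F$.

\begin{lemma}\label{lem: taylor}
Let $\gamma$ be an algebraic germ and put $y_i\coloneqq f^i(\gamma(0))$.
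There are real numbers $c_w\ge0$, zero for almost all places $w$, with the following property.
If $i\ge0$ and $w(X_l(y_i))$ is minimal among the coordinates of $y_i$, then for every $l'$ the coefficient $a_\beta$ of $u^\beta$ in $(X_{l'}/X_l)(f^i\circ\gamma)$ satisfies
$$w(a_\beta)\ge-(i+1)c_w|\beta|.$$
\end{lemma}

\begin{proof}
For $i=0$ this is Eisenstein's theorem, which here follows from Hensel's lemma at each place.

The morphism $f$ is given by finitely many tuples $(G_0,\dots,G_N)$ of forms.
Each tuple represents $f$ where it does not vanish, and together they have no zero on $X$.
By the Nullstellensatz there are $e_w\ge0$, almost all zero, such that
\begin{itemize}
\item every coefficient of these forms has valuation at least $-e_w$, and
\item at each point of $X(F)$ whose coordinates have minimal valuation $0$, one of the forms has valuation at most $e_w$.
\end{itemize}

Let $R_\rho$ be the ring of series with $w(a_\beta)\ge-\rho|\beta|$ for all $\beta$.
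Suppose that a germ has coordinates in $R_\rho$, one of them equal to $1$.
Choose the tuple and the index $l$ for which $G_l$ has least valuation at the centre of the germ.
Evaluate this tuple on the germ and divide by the constant term of $G_l$.
The resulting series lie in $R_{\rho+2e_w}$.
The $l$-th one has constant term $1$, so it is a unit of that ring.
Taking $c_w\ge2e_w$, we conclude by induction on $i$.
\end{proof}

\section{Slow subvarieties}\label{sec: slow}

\begin{definition}
For a subvariety $W\subseteq X$ of dimension $e>0$, put
$$D_n(W)\coloneqq H_n\cdot H^{e-1}\cdot W,\qquad \deg W\coloneqq D_0(W).$$
We call $W$ \emph{slow} if $D_n(W)$ is bounded by a polynomial in $n\ge0$.
Points are slow by convention.
\end{definition}

The notion does not depend on the ample class $H$, and it is unchanged when $f$ is replaced by an iterate.
Also, $W$ is slow if and only if $f(W)$ is slow.
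Any curve in a slow subvariety $W$, over any extension field, is slow.
Indeed, it is a component of a curve cut out on $W$ by hypersurfaces.

We first show that the other subvarieties grow fast in a uniform way.

\begin{lemma}\label{lem: gap}
There are constants $C>0$ and $\rho>1$, depending only on $(X,H,f)$, such that for every subvariety $W$ which is not slow and every $n\ge0$,
$$\max_{0\le i\le n}D_i(W)\ge\rho^n(2\deg W)^{-C}.$$
\end{lemma}

\begin{proof}
The integers $D_n=D_n(W)$ satisfy the linear recurrence given by the characteristic polynomial $\chi$ of $f^*$ on $\N^1(X)$.
For bounded $n$ we have $D_n=O(\deg W)$.
Write $\chi=\chi_0\chi_1$ with monic factors, where $\chi_1$ collects the roots of modulus greater than $1$.
Let $(E_n)$ be obtained from $(D_n)$ by applying $\chi_0$ of the shift operator.
This sequence is nonzero because $W$ is not slow, and it satisfies the recurrence $\chi_1$.

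Put $\mathbf{e}_n\coloneqq(E_n,\dots,E_{n+\deg\chi_1-1})$.
The entries of $\mathbf{e}_0\ne0$ are algebraic integers of the splitting field of $\chi$, and all their conjugates are $O(\deg W)$.
Taking the norm of a nonzero entry gives $\|\mathbf{e}_0\|\ge(2\deg W)^{-C'}$ for a constant $C'$.
Since all roots of $\chi_1$ lie outside the unit circle, $\|\mathbf{e}_n\|\ge c'\rho^n\|\mathbf{e}_0\|$ for constants $c'>0$ and $\rho>1$.
Finally, $\|\mathbf{e}_n\|=O(\max_{i<n+\deg\chi}D_i)$.
\end{proof}

Assume that $X_0$ does not vanish identically on $X$.
Put
$$\xi_{i,l}\coloneqq(X_l/X_0)\circ f^i,$$
and let $\cP_n$ be the $\FF$-span of the products $\prod_{i=0}^n\xi_{i,l_i}$ with $0\le l_i\le N$.
Since $\xi_{i,0}=1$, we have $\cP_n\subseteq\cP_{n+1}$.

\begin{lemma}\label{lem: independent}
There is a constant $C$ with the following property.
Let $W$ be a subvariety which is not slow and on which no $X_0\circ f^i$ vanishes identically, and let $M\ge2$.
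If $n\ge C\log(M\deg W)$, then the restriction of $\cP_n$ to $W$ has dimension greater than $M$ over $\FF$.
\end{lemma}

\begin{proof}
Let $h_W$ be the height on $\kk(W)$ defined as in Section \ref{subsec: heights}, now with constant field $\kk$, by the normalization of $W$ and the class $H$.
Then $D_i=D_i(W)$ is the height of $f^i|_W$, so
$$D_i/N\le\max_l h_W(\xi_{i,l})\le D_i.$$
Choose $C_0\ge1$ with $C_0H-H_1$ ample.
Then $D_{i+1}\le C_0D_i$.

For $s\ge1$, let $i_s$ be the least index with $D_{i_s}\ge(3NC_0)^s\deg W$.
Let $g_s$ be a function $\xi_{i_s,l}|_W$ of maximal height.
We get
$$h_W(g_s)<C_0(3NC_0)^s\deg W\le\tfrac13h_W(g_{s+1}).$$
Thus the $i_s$ increase strictly, and $h_W(g_s)>\sum_{s'<s}h_W(g_{s'})$.

The $2^m$ squarefree monomials in $g_1,\dots,g_m$ are linearly independent.
Otherwise, take $m$ minimal with a relation.
It gives $g_m=-G/G'$, where $G$ and $G'\neq0$ are combinations of squarefree monomials in $g_1,\dots,g_{m-1}$ with constant coefficients.
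This forces $h_W(g_m)\le\sum_{s<m}h_W(g_s)$, a contradiction.

Take the least $m$ with $2^m>M$.
The monomials are restrictions of elements of $\cP_{i_m}$, and $i_m=O(\log(M\deg W))$ by Lemma \ref{lem: gap}.
\end{proof}

Next we show that subexponential height growth spreads along a slow subvariety.

\begin{proposition}\label{prop: generic}
Suppose $\alpha_f(x)=1$.
Let $Z$ be a slow subvariety through $x$, defined over $K$, and let $y\in X(K(Z))$ be its generic point.
Then $h(f^n(y))\le e^{o(n)}$.
\end{proposition}

\begin{proof}
We may assume $\dim Z>0$.
Any two points of a variety over an algebraically closed field lie on an irreducible curve.
So, over a finite extension $F$ of $K(Z)$, there is a smooth projective geometrically connected curve $\Gamma$ with a nonconstant morphism $\nu\colon\Gamma\to Z_F$ and points $x',y'\in\Gamma(F)$ above $x,y$.
The degrees $d_n\coloneqq\deg\nu^*H_n$ are polynomially bounded.
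Choose $z\in F(\Gamma)$ which is a uniformizer at $x'$ and is regular at $y'$, and let $g$ be its degree.

Fix $n$ and an index $l$ with $X_l(f^n(x))\neq0$.
Then $X_l(f^n(y))\ne0$ as well.
It suffices to bound $h(\psi(y'))$ for each of the functions $\psi=(X_{l'}/X_l)\circ f^n\circ\nu$.

Since $\deg\psi\le d_n$, there is a nonzero polynomial $Q$ over $F$ of bidegree at most $(d_n,g)$ with $Q(z,\psi)=0$.
For any $Q$ of this bidegree, $Q(z,\psi)$ has at most $2gd_n$ poles.
Hence the equation $Q(z,\psi)=0$ is equivalent to the vanishing of the first $2gd_n+1$ Taylor coefficients at $x'$.
This is a linear system of size $O(d_n)$ in the coefficients of $Q$.

Put $h_w\coloneqq w(X_l(f^n(x)))-\min_{i}w(X_i(f^n(x)))$.
These numbers are nonnegative and have sum $h(f^n(x))$.
Apply Lemma \ref{lem: taylor} to the germ of $\nu$ at $x'$.
It writes $\psi$ as a quotient of two series with the stated bounds, and the constant term of the denominator has valuation $h_w$.
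So, for $i\le g$, the coefficient of $z^m$ in $\psi^i$ has valuation at least
$$-(g+m)h_w-m(n+1)c_w.$$
By Cramer's rule, the system has a nonzero solution $Q$ whose height is bounded by a fixed polynomial in $n$, $d_n$ and $h(f^n(x))$.
Thus $h(Q)\le e^{o(n)}$.

Dividing $Q$ by a power of $z-z(y')$ preserves the relation and does not increase the height.
We may therefore assume that $Q(z(y'),\cdot)$ is nonzero.
This polynomial has height at most $h(Q)+d_nh(z(y'))$, and $\psi(y')$ is one of its roots.
\end{proof}

\section{Auxiliary functions at a fixed point}\label{sec: aux}

In this section and the next we assume, aiming at a contradiction, that
$$\delta_f>1,\qquad\text{the orbit of $x$ is dense},\qquad\alpha_f(x)=1.$$
These assumptions pass to every iterate $f^m$.
For the density, note that the $f$-orbit is a finite union of images of the $f^m$-orbit under automorphisms, and that $X$ is irreducible.

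\subsection{The local setting}
Let $Z$ be a slow subvariety through $x$ of maximal dimension.
Since $\delta_f>1$, the variety $X$ is not slow, so $Z$ has codimension $r\ge1$.
By density and by maximality,
\begin{equation}\label{eq: maximal}
\begin{gathered}
f^j(Z)\ne Z\ \text{ for all } j>0,\\
\text{no subvariety strictly containing some $f^s(Z)$ is slow.}
\end{gathered}
\end{equation}
The singular locus of $X$ is $f$-invariant, so $x$ is a smooth point of $X$.
In particular, $X$ is smooth at the generic point of $Z$.
Enlarge $K$ so that $Z$ is defined over $K$.
Let $F\coloneqq K(Z)$, let $y\in X(F)$ be the generic point of $Z$, and put $y_i\coloneqq f^i(y)$.

Spread out to $\cZ\subset\cX\subseteq\PP^N_B$, where $B$ is a smooth affine $\FF$-variety with function field $K$ and $f$ is an automorphism of $\cX$ over $B$.
Choose a closed point $b\in\cZ$ at which $\cZ$ and $\cX$ are smooth over $B$.
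Renumber the coordinates so that $X_0(b)\ne0$.
Let $(\OO,\fm)$ be the local ring of $\cX$ at $b$.

All these data are defined over a finite field.
After replacing $f$ by an iterate, we may therefore assume that $f(b)=b$ and that $f^*$ is the identity on $\fm/\fm^2$.
Then all $\xi_{i,l}$ lie in $\OO$, and $(f^*-1)\fm^i\subseteq\fm^{i+1}$ for every $i$.
If $j$ is a power of $p$, then $(f^j)^*-1=(f^*-1)^j$, and hence
\begin{equation}\label{eq: frobenius}
((f^j)^*-1)\,\fm\subseteq\fm^{j+1}.
\end{equation}

We now turn $b$ into a place of $F$.
Choose a regular system of parameters $(t,z,\widetilde u)$ of $\OO$, where $t=(t_1,\dots,t_{\dim B})$ comes from $B$ and $\widetilde u=(\widetilde u_1,\dots,\widetilde u_r)$ generates the ideal of $\cZ$.
Put $\pi\coloneqq t_1$ and $u_i\coloneqq\widetilde u_i/\pi$.
On the blowup of $\cX$ at $b$, let $\Lambda\supseteq\OO$ be the local ring at the generic point of the intersection of the exceptional divisor with the strict transform of $\cZ$.
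Then $\Lambda$ is regular with parameters $\pi,u_1,\dots,u_r$, and $\fm\Lambda=\pi\Lambda$.
The prime ideal corresponding to $Z$ is
$$\fp_0\coloneqq(u_1,\dots,u_r).$$
The quotient $\OO_v\coloneqq\Lambda/\fp_0$ is the ring of the divisorial valuation $v=\ord_b$ of $F$.
We choose the polarized model of $F$ so that $v$ is a place with $v(\pi)=1$.

The ring $\Lambda$ is essentially \'etale over the polynomial ring in the coordinates $\pi$, $t_i/\pi$ $(i>1)$, $z_i/\pi$ and $u_i$.
By Hensel's lemma, the quotient map $\Lambda\to\OO_v$ has a unique lift
$$\iota\colon\Lambda\to\OO_v[[u]]$$
which sends each $u_i$ to itself and each $t_i$, $z_i$ to its class in $\OO_v$.
Comparing graded pieces, we obtain isomorphisms
\begin{equation}\label{eq: jets}
\Lambda/\fp_0^q\cong\OO_v[u]/(u)^q\qquad(q\ge1).
\end{equation}
In particular, $\iota$ is injective.
It is linear over $\OO(B)$, because $K$ is separable algebraic over $\FF(t)$.
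It therefore defines a germ $\gamma\in X(F[[u]])$ with $\gamma(0)=y$.
This germ is algebraic, being the local inverse of the \'etale map $u$ on the slice $\{z=z(y)\}\subseteq X_F$.
Let $c_w$ be given by Lemma \ref{lem: taylor} for $\gamma$, and fix a constant $c\ge\max\{1,\sum_wc_w\}$.

The automorphism $f$ acts trivially on the exceptional divisor, so it acts on $\Lambda$, and it fixes $\pi$.
Dividing \eqref{eq: frobenius} by $\pi$ gives
\begin{equation}\label{eq: contact}
(f^j)^*\fp_0\subseteq\fp_0+\pi^j\Lambda\qquad\text{for every power $j$ of $p$.}
\end{equation}

\subsection{Construction of the functions}

\begin{lemma}\label{lem: base locus}
There is a constant $C_1>0$ with the following property.
Let $\tau\ge2$ and $n\ge C_1\log\tau$ be integers.
Then no subvariety strictly containing some $f^s(Z)$ is annihilated by all the functions in $\cP_n\cap\fm^\tau$.
\end{lemma}

\begin{proof}
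Since $f^s(\cZ)$ contains $b$, no $X_0\circ f^i$ vanishes identically on $f^s(Z)$.
So the elements of $\cP_n$ are regular at the generic point of every subvariety containing $f^s(Z)$.

Let $W$ be a subvariety strictly containing $f^s(Z)$.
It is not slow, by \eqref{eq: maximal}.
We have $\dim_{\FF}\OO/\fm^\tau\le\tau^{\dim\cX}$.
Hence Lemma \ref{lem: independent} gives an element $P\in\cP_{n'}\cap\fm^\tau$ with $P|_W\neq0$ and $n'=O(\log(\tau\deg W))$.
The numerator of $P$ is a section of $H_0+\cdots+H_{n'}$.
With $C_0$ as in the proof of Lemma \ref{lem: independent}, every component of its zero divisor on $W$ has degree at most
$$\sum_{i\le n'}D_i(W)\le(n'+1)C_0^{n'}\deg W\le(\tau\deg W)^{O(1)}.$$
The implied constants do not depend on $s$, $\tau$ or $W$.

Suppose that $Y\supsetneq f^s(Z)$ is annihilated by $\cP_n\cap\fm^\tau$.
Start from $W=X$, and repeatedly replace $W$ by a component of the above zero divisor which contains $Y$.
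This is possible as long as $n'\le n$.
During the first $d$ steps all degrees are $\tau^{O(1)}$, so all the $n'$ are $O(\log\tau)$.
For $C_1$ large we can thus perform $d$ steps and reach a point containing $Y$.
This is absurd, since $\dim Y>0$.
\end{proof}

\subsection{Sizes}
The next definition allows a different trivialization at each place.

\begin{definition}
A series $G\in F[[u]]$ has \emph{size} $(A,\rho)$ if there are numbers $A_w\ge0$, almost all zero and with $\sum_wA_w\le A$, and series $U_w\in F[[u]]$ with constant term $1$, such that for every place $w$ the coefficient of $u^\beta$ in $U_wG$ has valuation at least $-A_w-\rho c_w|\beta|$.
\end{definition}

Both $A$ and $\rho$ may be increased.
A product of series of sizes $(A,\rho)$ and $(A',\rho)$ has size $(A+A',\rho)$.
Multiplication by $U_w$ does not change the leading form.
So, if $G\ne0$ has size $(A,\rho)$ and order $T$, the product formula gives
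\begin{equation}\label{eq: liouville}
v(a)\le A+c\rho T
\end{equation}
for every nonzero coefficient $a$ of its leading form.

\begin{lemma}\label{lem: size}
Let $s\ge0$.
\begin{enumerate}
\item If $P\in\cP_n$, then $\iota(P\circ f^s)$ has size $\bigl(\sum_{i=0}^nh(y_{s+i}),\,s+n+1\bigr)$.
\item If $\psi\in\OO(B)[\xi_{0,1},\dots,\xi_{0,N}]$, then $\iota(\psi\circ f^s)$ has size $(A,s+1)$ for some $A$ depending on $\psi$ and $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $w$, and let $l_i$ index a coordinate of $y_{s+i}$ of least valuation.
Put $G\coloneqq\iota(\prod_{i=0}^n\xi_{s+i,l_i})$.
Then $\iota(P\circ f^s)/G$ is an $\FF$-linear combination of products of series estimated in Lemma \ref{lem: taylor}.
So (1) holds with $U_w=G(0)/G$ and $A_w=-w(G(0))$.
These $A_w$ are nonnegative and add up to $\sum_ih(y_{s+i})$.
For (2), use $G=\iota(\xi_{s,l_0})^{\deg\psi}$ in the same way, and enlarge $A_w$ to absorb the coefficients of $\psi$.
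\end{proof}

We also need a version of \eqref{eq: liouville} for determinants.
Put $N(q)\coloneqq\binom{q+r-1}{r}$, the dimension of $F[u]/(u)^q$.
Call an ordered $F$-basis $G_1,\dots,G_{N(q)}$ of this algebra \emph{adapted} if $G_i,\dots,G_{N(q)}$ span an ideal for every $i$.

\begin{lemma}\label{lem: determinant}
Suppose that series $G_1,\dots,G_{N(q)}$ of size $(A,\rho)$ reduce to an adapted basis of $F[u]/(u)^q$.
Then their determinant $\Delta$ in the monomial basis satisfies
$$v(\Delta)\le N(q)(A+c\rho q).$$
\end{lemma}

\begin{proof}
The ideal $(u)$ annihilates the successive quotients of a full flag of ideals.
Multiplying each $G_i$ by its own series with constant term $1$ is therefore a unipotent change of basis, and it preserves $\Delta$.
Let $A_{i,w}$ be the local constants of $G_i$.
We obtain
$$w(\Delta)\ge-\sum_iA_{i,w}-N(q)\rho c_wq$$
at every place.
Sum over $w\ne v$ and apply the product formula.
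\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec: proof}

We keep the assumptions and notation of Section \ref{sec: aux}.
Fix
$$\varepsilon\coloneqq\frac1{2+4c},\qquad\eta\coloneqq\frac{\varepsilon^r}{8cC_1}.$$
Let $j$ be a sufficiently large power of $p$, and put
$$\sigma\coloneqq(f^j)^*,\quad\tau\coloneqq\lceil e^{\eta j}\rceil,\quad n\coloneqq\lceil C_1\log\tau\rceil,\quad T\coloneqq\Bigl\lfloor\frac{\tau}{2cj}\Bigr\rfloor.$$
Then
\begin{equation}\label{eq: n}
c(n+1)\le\varepsilon^rj/4,
\end{equation}
and in particular $n+1\le j$.
By Proposition \ref{prop: generic}, the sum $\sum_{i\le2j}h(y_i)$ is at most $e^{o(j)}$, hence at most $T$.
Lemma \ref{lem: size} now shows that, for every $P\in\cP_n$,
\begin{equation}\label{eq: sizes}
\iota(P)\text{ has size }(T,n+1),\qquad\iota(\sigma P)\text{ has size }(T,2j).
\end{equation}

Let $P_1,\dots,P_m$ be a basis of $\cP_n\cap\fm^\tau$.
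Let $\fp_1\coloneqq\sigma^{-1}(\fp_0)$ be the prime of $\Lambda$ corresponding to $f^j(Z)$.
The primes $\fp_0$ and $\fp_1$ have the same height, and they are distinct by \eqref{eq: maximal}.

\begin{claim}\label{cla: order}
Each $P=P_i$ satisfies $\ord\iota(P)\ge T$ and $\ord\iota(\sigma P)\ge\varepsilon T$.
\end{claim}

\begin{proof}
Since $P\in\pi^\tau\Lambda$, every coefficient of $\iota(P)$ has valuation at least $\tau$ at $v$.
By \eqref{eq: liouville} and \eqref{eq: sizes}, we have $\tau\le T+cj\ord\iota(P)$.
As $\tau\ge2cjT$, this gives the first inequality.
Thus $P\in\fp_0^T$ by \eqref{eq: jets}.

It follows from \eqref{eq: contact} that $\sigma P\in(\fp_0+\pi^j\Lambda)^T$.
Let $T'$ be the order of $\iota(\sigma P)$; we may assume $T'<T$.
The coefficients of order $T'$ have valuation at least $j(T-T')$ at $v$.
Hence
$$j(T-T')\le T+2cjT'$$
by \eqref{eq: liouville} and \eqref{eq: sizes}.
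Since $j\ge2$, this gives $T'\ge\varepsilon T$.
\end{proof}

Let $S$ be the localization of $\Lambda$ at the complement of $\fp_0\cup\fp_1$.
It is a semilocal $K$-algebra with maximal ideals $\fp_0S$ and $\fp_1S$.
Put $\fb\coloneqq(P_1,\dots,P_m)S$.
This ideal lies in both maximal ideals by Claim \ref{cla: order}, and $S/\fb$ has finite length by Lemma \ref{lem: base locus}.

Choose $\psi_1,\dots,\psi_g\in S$ such that the ideals $\fb+(\psi_i,\dots,\psi_g)$, for $1\le i\le g+1$, give a composition series of $S/\fb$.
The $\psi_i$ generate the unit ideal, since $\fb$ lies in the Jacobson radical.
The ring $S$ is a localization of $\OO(B)[\xi_{0,1},\dots,\xi_{0,N}]\subseteq\Lambda$.
After multiplying by units, we may assume that the $\psi_i$ lie in this subring.
By Lemma \ref{lem: size}, there is a number $A$ such that all $\iota(\psi_i)$ have size $(A,n+1)$ and all $\iota(\sigma\psi_i)$ have size $(A,2j)$.

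From now on $j$ and all the above choices are fixed.
Let $q$ be an integer tending to infinity, and put $q'\coloneqq\lfloor\varepsilon q\rfloor$.
Consider the $S$-module
$$M\coloneqq M_0\oplus M_1,\qquad M_0\coloneqq S/\fp_0^qS,\quad M_1\coloneqq S/\fp_1^{q'}S.$$
It is a quotient of $S$ by the Chinese remainder theorem.
We identify $M_0$ with $F[u]/(u)^q$ through $\iota$, and $M_1$ with $F[u]/(u)^{q'}$ through $\iota\circ\sigma$.

\begin{claim}\label{cla: series}
There is a composition series $M=E_1\supset E_2\supset\cdots\supset0$ in which each quotient $E_\nu/E_{\nu+1}$ is generated by the image of an element
$$\theta_\nu=P^a\psi_i\in\Lambda,\qquad P^a\coloneqq P_1^{a_1}\cdots P_m^{a_m},\quad |a|\,T\le q.$$
\end{claim}

\begin{proof}
Order the exponents $a$ by total degree, breaking ties arbitrarily.
Order the elements $P^a\psi_i$ first by $a$ and then by $i$.
The tails of this sequence generate a decreasing chain of ideals starting with $S$.

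One of the two maximal ideals multiplies $\psi_i$ into $\fb+(\psi_{i+1},\dots,\psi_g)$.
Moreover, $P^a\fb$ lies in the ideal generated by the elements $P^{a'}\psi_{i'}$ with $|a'|=|a|+1$.
So each successive quotient of the chain is zero or simple.
By Claim \ref{cla: order}, the image of $P^a$ in $M$ vanishes when $|a|T\ge q$.
It remains to map the chain to $M$ and delete repetitions.
\end{proof}

Every submodule of $M$ is the direct sum of its intersections with $M_0$ and $M_1$.
Say that $\nu$ has \emph{type} $s\in\{0,1\}$ if $E_\nu/E_{\nu+1}\cong S/\fp_sS$.
The $M_s$-components of the $\theta_\nu$ of type $s$ form an adapted basis of $M_s$.
Let $\Delta_s\in F^*$ be its determinant in the monomial basis.
By \eqref{eq: sizes} and Claim \ref{cla: series}, the series $\iota(\theta_\nu)$ have size $(q+A,n+1)$, and the series $\iota(\sigma\theta_\nu)$ have size $(q+A,2j)$.
Lemma \ref{lem: determinant} gives
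\begin{equation}\label{eq: upper}
\begin{aligned}
v(\Delta_0)&\le N(q)\bigl(q+A+c(n+1)q\bigr),\\
v(\Delta_1)&\le N(q')\bigl(q+A+2cjq'\bigr).
\end{aligned}
\end{equation}
The contact of $Z$ with $f^j(Z)$ gives a bound in the opposite direction.

\begin{claim}\label{cla: lower}
We have $v(\Delta_0)+v(\Delta_1)\ge j(q-q')N(q')$.
\end{claim}

\begin{proof}
Let $L'\coloneqq\Lambda/\fp_0^q\oplus\Lambda/\fp_1^{q'}\subseteq M$, and let $L\subseteq L'$ be the image of $\Lambda$.
By \eqref{eq: jets}, the two summands of $L'$ are the $\OO_v$-lattices in $M_0$ and $M_1$ spanned by the monomials.
Filter $L$ and $L'$ by their intersections with the $E_\nu$.

Suppose that $\nu$ has type $s$.
Then $\gr_\nu L'$ is free of rank one over $\Lambda/\fp_s\cong\OO_v$, and its submodule $\gr_\nu L$ contains the nonzero class of $\theta_\nu$.
Compute $\Delta_s$ in an $\OO_v$-basis of the monomial lattice which is compatible with the flag.
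The matrix is triangular, so
$$v(\Delta_s)=\sum_{\nu\text{ of type }s}\len(\gr_\nu L'/\Lambda\theta_\nu).$$
Here and below, lengths are taken over $\Lambda$.
Consequently,
\begin{align*}
v(\Delta_0)+v(\Delta_1)&\ge\sum_\nu\len(\gr_\nu L'/\gr_\nu L)=\len(L'/L)\\
&=\len\Lambda/(\fp_0^q+\fp_1^{q'})=\len\Lambda/(\sigma(\fp_0)^q+\fp_0^{q'}).
\end{align*}
By \eqref{eq: contact}, the last ideal is contained in $\fp_0^{q'}+\pi^{j(q-q')}\Lambda$.
This ideal has colength $j(q-q')N(q')$ by \eqref{eq: jets}.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{mainthm}]
Combine Claim \ref{cla: lower} with \eqref{eq: upper}, divide by $qN(q)$, and let $q\to\infty$.
The number $A$ does not depend on $q$, and $N(q')/N(q)\to\varepsilon^r$.
We obtain
$$j(1-\varepsilon)\varepsilon^r\le1+c(n+1)+\varepsilon^r(1+2cj\varepsilon).$$
Our choice of $\varepsilon$ gives $1-\varepsilon-2c\varepsilon=1/2$.
Together with \eqref{eq: n}, this yields
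$$\varepsilon^rj/2\le2+c(n+1)\le2+\varepsilon^rj/4.$$
Since $\varepsilon$ does not depend on $j$, this is false for large $j$.
Hence $\alpha_f(x)>1$.
\end{proof}

\section{Proof of Corollaries \ref{maincor: entropy}, \ref{maincor: ksc} and \ref{maincor: threefold}}\label{sec: cor}

\begin{proof}[Proof of Corollary \ref{maincor: entropy}]
A suitable $m$ exists: the automorphism $f$ permutes the components of the orbit closure, and we may take an iterate which fixes each of them.
Conditions (1) and (2) are equivalent by Lemma \ref{lem: alpha}(1).
We may assume $\dim Y>0$.
Put $g\coloneqq f^m|_Y$, so that $\alpha_g(x)=\alpha_f(x)^m$.
Theorem \ref{mainthm}, applied to $g$, shows that (1) implies (3).
Conversely, if $\alpha_g(x)>1$, then $\delta_g\ge\alpha_g(x)>1$ by Lemma \ref{lem: alpha}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor: ksc}]
The first assertion follows from Theorem \ref{mainthm} and Lemma \ref{lem: alpha}(2).
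It gives KSC when $\delta_f>1$ and all multipliers greater than $1$ equal $\mu_1(f)=\delta_f$.
When $\delta_f=1$, KSC follows from Lemma \ref{lem: alpha}(2) alone.
Finally, $\lambda_2(f)\le\lambda_1(f)$ means that $\mu_i(f)\le1$ for all $i\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor: threefold}]
We have $\mu_1\mu_2\mu_3=1$, so $\mu_3\le1$.
By Corollary \ref{maincor: ksc}, KSC can fail only if $1<\mu_2<\mu_1$, that is, only if $\lambda_1<\lambda_2<\lambda_1^2$.
The projection formula gives $\lambda_i(f^{-1})=\lambda_{3-i}(f)$.
So at least one of $f$ and $f^{-1}$ satisfies $\lambda_2\le\lambda_1$.
\end{proof}

\end{document}
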